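\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Ki}{K_\infty}
\newcommand{\bK}{\mathbf K}
\newcommand{\bS}{\mathbf S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\size}{\operatorname{size}}

\title[Hypothesis $K^*$ in function fields]{Hypothesis $K^*$ in Function Fields and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
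\keywords{function field, Waring's problem, Hypothesis $K^*$, large sieve, geometry of numbers, determinant method}
\subjclass[2020]{11P05, 11T55, 11D45, 11N35, 11H06}

\begin{document}

\begin{abstract}
Hypothesis $K^*$, the mean square form of a conjecture of Hardy and Littlewood, predicts that the equation $x_1^k+\dots+x_k^k=y_1^k+\dots+y_k^k$ has $O(P^{k+\varepsilon})$ solutions of size at most $P$. We prove this over $\F_q[T]$ for every $k$ and every finite field of characteristic greater than $k$. It was previously known for $k\le 3$. As an application, the asymptotic formula in Waring's problem holds with $2k+1$ variables over each of these fields, with no assumption that $q$ is large. We also prove Zhao's conjecture on the large sieve with $k$-th power moduli over $\F_q[T]$, for every $q$ coprime to $k$. The proofs attach a lattice of tangent vectors to each solution, and use its successive minima in a determinant method for the derivatives of the solutions.
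\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $k\ge2$ and let $r_k(N)$ count the representations of $N$ as a sum of $k$ positive $k$-th powers. Hypothesis $K$ of Hardy and Littlewood \cite{HL} asserts that $r_k(N)\ll N^{\varepsilon}$. Mahler \cite{M1936} showed that this is false for $k=3$. For applications to Waring's problem, however, it is enough to know that
\begin{equation}\label{eq:Kstar}
\sum_{N\le P^k}r_k(N)^2\ll P^{k+\varepsilon},
\end{equation}
which following Hooley \cite{Hoo97} is called Hypothesis $K^*$. It says that the equation
\begin{equation}\label{eq:main}
x_1^k+\dots+x_k^k=y_1^k+\dots+y_k^k
\end{equation}
has hardly more solutions than the diagonal ones. It would give the asymptotic formula for sums of $2k+1$ $k$-th powers, whereas the methods based on Vinogradov's mean value theorem \cite{BDG,W2019} need about $k^2$ variables. Over $\mathbb Z$, the bound \eqref{eq:Kstar} is open for every $k\ge3$. For $k=3$, Hooley \cite{Hoo97} and Heath-Brown \cite{HB98} derived it from the Riemann hypothesis for certain Hasse--Weil $L$-functions.

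These questions have close analogues in $\F_q[T]$, where they have been studied by a number of authors:
\begin{enumerate}
\item Kubota \cite{Kub}, Liu and Wooley \cite{LW} and Yamagishi \cite{Yam} developed the circle method for Waring's problem. When the characteristic exceeds $k$, the number of variables in Yamagishi's asymptotic formula is quadratic in $k$.
\item Glas and Hochfilzer \cite{GH} proved Hypothesis $K^*$ for $k=3$, using the Riemann hypothesis over finite fields.
\item Sawin \cite{Saw}, developing an idea of Pugin, treated the minor arc sums as complete sums over $\F_q$ and estimated their singular loci. This gives an asymptotic formula with a linear number of variables when $q$ is large. Hase-Liu \cite{HL26} has recently carried this line of work into the range of more than $2k$ variables.
\item For the related problem of the large sieve with power moduli, Bag, Baier, Chakraborty and Lynch \cite{BBCL} obtained Zhao's conjecture in the limit $q\to\infty$, by means of tangent spaces and B\'ezout's theorem.
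\end{enumerate}
The geometric approach in (3) and (4) views a polynomial of degree less than $m$ as a point of $\F_q^m$. Betti numbers and B\'ezout numbers then cost a factor exponential in $m$. When $q$ is fixed this is a fixed power of $P=q^m$, which is too much for a statement such as \eqref{eq:Kstar}.

In this paper we avoid this loss, and prove Hypothesis $K^*$ over $\F_q[T]$ for all $k$ and all $q$ of characteristic greater than $k$. We keep the number of variables bounded and regard the tangent space at a solution as an $\F_q[T]$-lattice. If this lattice has no short vectors, then in suitable coordinates each derivative of the solution is very close to a polynomial in the earlier derivatives. A determinant argument lifts these approximate relations to exact ones. In positive characteristic, sufficiently many exact relations between the derivatives leave room for very few solutions.

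Several ingredients have well-known sources. The determinant method is due to Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB02}, and we use it with standard monomials as in Broberg \cite{Bro}. Our gain comes from a harmonic sum over the orders of the derivatives, as in the construction of jet differentials by Green and Griffiths \cite{GG} and Demailly \cite{Dem}. Derivatives of unknown polynomials also appear as auxiliary variables in the list decoding algorithm of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}. We pass to an irreducible variety using coarse pseudo-finite dimension, as in Hrushovski \cite{Hru}.

\subsection{Overview}
The paper is arranged as follows.
\begin{enumerate}
\item Section \ref{sec:results} states our results and compares them with earlier bounds.
\item Section \ref{sec:prelim} collects facts about Hasse derivatives, standard monomials and exponential sums, and Section \ref{sec:lattices} recalls what we need from the geometry of numbers.
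\item Section \ref{sec:counting} contains most of the work. There we bound the number of solutions to a polynomial system by the number of short vectors in their tangent lattices.
\item In Section \ref{sec:fractions} we apply this bound to fractions whose denominators are products of powers, which gives the large sieve inequality.
\item In Section \ref{sec:powers} we apply it again, to the equation \eqref{eq:main}. The tangent lattices that arise are controlled on average by the result of Section \ref{sec:fractions}.
\end{enumerate}

\subsection{Notation}
Throughout, $q$ is a fixed power of a prime $p$. We write
$$A=\F_q[T],\qquad K=\F_q(T),\qquad \Ki=\F_q((1/T)).$$
The absolute value on $\Ki$ satisfies $|x|=q^{\deg x}$ for $x\in A$, and $\|\cdot\|$ is the maximum norm on vectors and matrices. We set
$$\cI_m=\{x\in A:\deg x<m\},\qquad \T=\{\alpha\in\Ki:|\alpha|<1\},$$
and give $\T$ the Haar measure of total mass $1$. Each $\alpha\in\Ki$ is uniquely the sum of a polynomial and a fractional part $\{\alpha\}\in\T$. If $a$ is the coefficient of $T^{-1}$ in $\alpha$, we put $e(\alpha)=\exp(2\pi i\operatorname{Tr}_{\F_q/\F_p}(a)/p)$.

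A factor $q^{o(m)}$ stands for a quantity which is $O(q^{\varepsilon m})$ for every $\varepsilon>0$. Implied constants may depend on $q$, $\varepsilon$ and any parameters described as fixed. Appendix \ref{app} lists the notation of Section \ref{sec:counting}.

\section{Statements of results}\label{sec:results}

\subsection{Equal sums of powers}
For fixed $k\ge2$ we define
$$f_m(\alpha)=\sum_{x\in\cI_m}e(\alpha x^k).$$
By orthogonality, the $2k$-th moment of $f_m$ is the number of solutions to \eqref{eq:main} with all variables in $\cI_m$. Our main result is the following.

\begin{thm}\label{thm:K}
Suppose $p>k$. Then
$$\int_\T|f_m(\alpha)|^{2k}\,d\alpha\le q^{km+o(m)}.$$
\end{thm}

The diagonal solutions show that the exponent is best possible. The case $k=2$ is classical and the case $k=3$ is due to Glas and Hochfilzer \cite{GH}. To our knowledge, the bound was not known for any pair $(k,q)$ with $k\ge4$.

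H\"older's inequality, the trivial bound $|f_m|\le q^m$ and the Cauchy--Schwarz inequality immediately give the following.

\begin{cor}\label{cor:moments}
Suppose $p>k$. For every fixed real $s>0$ we have
$$\int_\T|f_m(\alpha)|^{s}\,d\alpha\le q^{sm/2+o(m)}+q^{(s-k)m+o(m)}.$$
Moreover, at least $q^{km-o(m)}$ polynomials are of the form $x_1^k+\dots+x_k^k$ with $x_1,\dots,x_k\in\cI_m$.
\end{cor}

\begin{rem}
Some condition on $p$ is needed in Theorem \ref{thm:K}. If $p\mid k$ then the left side of \eqref{eq:main} takes at most $q^{km/p}$ values, so there are at least $q^{(2k-k/p)m}$ solutions. We do not treat the case where $p<k$ and $p\nmid k$. We also note that the proof uses a compactness argument, so the $o(m)$ terms are ineffective.
\end{rem}

\subsection{Waring's problem}
Let $N\in A$ be non-constant and put $h=\lceil(\deg N)/k\rceil$. We let $R_{s,k}(N)$ count the solutions to
$$x_1^k+\dots+x_s^k=N,\qquad x_i\in A,\quad\deg x_i\le h.$$
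Let $J_\infty(N)$ be the number of non-zero $y\in\F_q^s$ for which $y_1^k+\dots+y_s^k$ equals the coefficient of $T^{kh}$ in $N$, and let
$$\mathfrak S_{s,k}(N)=\sum_{g\text{ monic}}\ \sum_{\substack{|a|<|g|\\ \gcd(a,g)=1}}\Bigg(\frac1{|g|}\sum_{|x|<|g|}e\Big(\frac{ax^k}{g}\Big)\Bigg)^{s}e\Big(-\frac{aN}{g}\Big).$$

\begin{thm}\label{thm:waring}
Suppose $p>k$, and fix $s\ge2k+1$. There exists $\delta>0$ such that
$$R_{s,k}(N)=\mathfrak S_{s,k}(N)J_\infty(N)q^{(s-k)h}+O\big(q^{(s-k-\delta)h}\big),$$
and $1\ll\mathfrak S_{s,k}(N)J_\infty(N)\ll1$. In particular, $R_{s,k}(N)>0$ whenever $\deg N$ is sufficiently large.
\end{thm}

For general $q$ with $p>k$, the asymptotic formula is proved in \cite[Theorem 1.4]{Yam} for $s\ge2k^2-2\lfloor\log k/\log2\rfloor$, and for $s\ge 2k^2-11$ when $k\ge8$. The result of \cite[Theorem 1.2]{Saw} requires $q>(k+1)^{2(k-1)}$, and for $k\ge5$ it allows $s\ge4k-5$ once $p$ and $q$ are large. Theorem \ref{thm:waring} attains the range $s>2k$ of \cite{HL26}, and it applies even when $q$ is the least prime exceeding $k$.

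\subsection{The large sieve with power moduli}
Zhao \cite{Zhao} conjectured that, up to a factor $Q^\varepsilon$, the large sieve constant for the moduli $g^k$ with $g\le Q$ and an interval of length $N$ is $Q^{k+1}+N$. This remains open over $\mathbb Z$. The problem over $\F_q[T]$ was studied by Baier and Singh \cite{BS}, and we prove the following.

\begin{thm}\label{thm:sieve}
Suppose $p\nmid k$. For all positive integers $Q,N$ and all complex numbers $c_u$ we have
\begin{align*}
\sum_{\substack{g\text{ monic}\\ \deg g\le Q}}\ \sum_{\substack{|a|<|g|^k\\ \gcd(a,g)=1}}&\Bigg|\sum_{u\in\cI_N}c_u\,e\Big(\frac{au}{g^k}\Big)\Bigg|^2\\
&\le q^{o(Q)}\big(q^{(k+1)Q}+q^N\big)\sum_{u\in\cI_N}|c_u|^2.
\end{align*}
\end{thm}

The bound of \cite{BBCL} has a factor exponential in $Q$ in place of $q^{o(Q)}$. For square moduli this factor is essentially $2^Q$.

\section{Preliminaries}\label{sec:prelim}

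\subsection{Hasse derivatives}
For $j\ge0$ and $x=\sum_ia_iT^i\in\Ki$ we set
$$D_jx=\sum_i\binom ija_iT^{i-j},$$
and we apply $D_j$ to vectors coordinatewise. These operators preserve $A$ and $K$ and satisfy $|D_jx|\le|x|$. The map $x\mapsto x(T+w)=\sum_j(D_jx)w^j$ is a ring homomorphism from $\Ki$ to $\Ki[[w]]$.

If $r$ is a power of $p$ then $(T+w)^r=T^r+w^r$. Hence for $x\in\F_q[T^r]$ the series $x(T+w)$ involves only powers of $w^r$.

\begin{lem}\label{lem:chain}
Let $F\in\Ki[X_1,\dots,X_n]$ have degree at most $d$, and let $j\ge1$. There is a polynomial $G_j$ of degree at most $d$, depending only on $F$ and $j$, such that for all $x\in A^n$
$$D_j(F(x))=\sum_{a=1}^n\frac{\partial F}{\partial X_a}(x)\,D_jx_a+G_j(x,D_1x,\dots,D_{j-1}x).$$
Each monomial of $G_j$ is a monomial in $x$ multiplied by a possibly empty product $D_{i_1}x_{a_1}\cdots D_{i_h}x_{a_h}$, where
\begin{equation}\label{eq:orders}
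1\le i_1,\dots,i_h<j,\qquad i_1+\dots+i_h\le j.
\end{equation}
If $r$ is a power of $p$, the same statement holds for $x\in\F_q[T^r]^n$ with each $D_i$ replaced by $D_{ri}$. In both cases, if $F$ has coefficients in $K$ then so does $G_j$.
\end{lem}

\begin{proof}
Substitute $T+w$ for $T$ in $x$ and in the coefficients of $F$, and compare the coefficients of $w^j$, respectively $w^{rj}$.
\end{proof}

Let $r$ be a power of $p$. Each $x\in A$ can be written uniquely as $\sum_{l<r}T^lx^{(l)}$ with $x^{(l)}\in\F_q[T^r]$. We call the $x^{(l)}$ the \emph{components of level $r$} of $x$. Expanding $x(T+w)$ gives
\begin{equation}\label{eq:components}
D_{rj+i}\,x=\sum_{l=i}^{r-1}\binom liT^{l-i}D_{rj}\,x^{(l)},\qquad 0\le i<r,\quad j\ge0.
\end{equation}
This system is unitriangular. Thus the $D_{rj}x^{(l)}$ are fixed $A$-linear combinations of $D_{rj}x,\dots,D_{rj+r-1}x$, and conversely.

\subsection{Standard monomials}
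Consider a polynomial ring in finitely many variables over a field, with a positive weight attached to each variable. We order the monomials by weight and break ties lexicographically. Given an ideal $\mathfrak a$, a monomial is \emph{standard} if it is not the leading monomial of any element of $\mathfrak a$. The next lemma is well known; see \cite[Chapter 5, \S3]{CLO}.

\begin{lem}\label{lem:standard}
The standard monomials are linearly independent modulo $\mathfrak a$, and every divisor of a standard monomial is standard. Every monomial of weight $H$ is congruent modulo $\mathfrak a$ to a linear combination of standard monomials of weight at most $H$.
\end{lem}

\subsection{Exponential sums}
For $x\in A$, the integral of $e(\alpha x)$ over $\T$ is $1$ if $x=0$ and $0$ otherwise. We also have
\begin{equation}\label{eq:linear}
\sum_{y\in\cI_m}e(\beta y)=\begin{cases}q^m,&|\{\beta\}|<q^{-m},\\0,&\text{otherwise};\end{cases}
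\end{equation}
see \cite[Lemmas 1 and 7]{Kub}. We let $\mathfrak M_m$ be the set of $\alpha\in\T$ for which there exist coprime $a,g\in A$, with $g$ monic, such that
$$\deg g\le m,\qquad|g\alpha-a|<q^{-(k-1)m}.$$
The following evaluation of the major arcs is \cite[Theorem 2.1]{Yam}, which rests on \cite{Kub} and \cite[Lemma 5.2]{LW}. It is stated there for $N$ which are sums of $k$-th powers, and when $p>k$ every polynomial has this property \cite[Lemma 28]{Kub}.

\begin{lem}\label{lem:major}
Suppose $p>k$, and fix $s\ge2k+1$. There exists $\delta>0$ such that, with $h=\lceil(\deg N)/k\rceil$ and $m=h+1$,
$$\int_{\mathfrak M_m}f_m(\alpha)^se(-N\alpha)\,d\alpha=\mathfrak S_{s,k}(N)J_\infty(N)q^{(s-k)h}+O\big(q^{(s-k-\delta)h}\big).$$
Moreover, $1\ll\mathfrak S_{s,k}(N)J_\infty(N)\ll1$.
\end{lem}

We also need Weyl's inequality, which in this setting is due to Kubota. We include the short proof.

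\begin{lem}\label{lem:weyl}
Suppose $p>k$. For $\alpha\in\T\setminus\mathfrak M_m$ we have
$$|f_m(\alpha)|\le q^{(1-2^{1-k})m+o(m)}.$$
\end{lem}

\begin{proof}
Differencing $k-1$ times over the group $\cI_m$, and using \eqref{eq:linear} and $p\nmid k!$, we obtain
$$|f_m(\alpha)|^{2^{k-1}}\le q^{(2^{k-1}-k+1)m}\,\big|\{u\in\cI_m^{k-1}:|\{\alpha u_1\cdots u_{k-1}\}|<q^{-m}\}\big|.$$
By Dirichlet's theorem there are coprime $a,g$ with $g$ monic, $\deg g\le(k-1)m$ and $|g\alpha-a|<q^{-(k-1)m}$. As $\alpha\notin\mathfrak M_m$, we have $\deg g>m$. For $v\in\cI_{(k-1)m}$ the condition $|\{\alpha v\}|<q^{-m}$ is then equivalent to $|\{av/g\}|<q^{-m}$, which holds for exactly $q^{(k-2)m}$ values of $v$. A non-zero $v$ has $q^{o(m)}$ divisors \cite[Lemma 1]{CS}, and $O(q^{(k-2)m})$ tuples $u$ have product zero. So the set above has at most $q^{(k-2)m+o(m)}$ elements, and the result follows.
\end{proof}

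\section{Background on lattices}\label{sec:lattices}

Let $J$ be an $n'\times n$ matrix over $\Ki$ of rank $n$. We let $\sigma_1\le\dots\le\sigma_n$ be the successive minima of $A^n$ with respect to the norm $y\mapsto\|Jy\|$. That is, $\sigma_i$ is the least real number such that $A^n$ contains $i$ linearly independent vectors of norm at most $\sigma_i$. Each $\sigma_i$ is a power of $q$.

We use two results. The first is due to Mahler \cite{M1941} and the second is the exact lattice point count of Bagshaw and Kerr; see \cite[Corollary 5.3 and Lemma 6.2]{BK}.

\begin{lem}\label{lem:mahler}
Suppose $n'=n$. Then $A^n$ has a basis $u_1,\dots,u_n$ with $\|Ju_i\|=\sigma_i$, and $\sigma_1\cdots\sigma_n=|\det J|$. Moreover,
$$|\{y\in A^n:\|Jy\|\le1\}|=\prod_{i=1}^n\Big\lceil\frac q{\sigma_i}\Big\rceil.$$
\end{lem}

We apply these in the following form, where $n'$ is arbitrary.

\begin{lem}\label{lem:reduced}
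\begin{enumerate}
\item[(a)] For every integer $\lambda\ge0$,
$$|\{y\in A^n:\|Jy\|\le q^\lambda\}|\le q^{n\lambda}\,|\{y\in A^n:\|Jy\|\le1\}|.$$
\item[(b)] There exist $U\in\mathrm{SL}_n(A)$ and an $n\times n'$ matrix $\Lambda$ over $\Ki$ such that $\|JU\|\le\|J\|$, $\|\Lambda\|\le\sigma_1^{-1}$ and $\Lambda JU$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
Row operations over the valuation ring of $\Ki$ give an isometry $B$ of $\Ki^{n'}$ such that $BJ$ consists of an invertible $n\times n$ block above a block of zeros. So we may assume $n'=n$.

Part (a) follows by applying the formula of Lemma \ref{lem:mahler} to $J$ and to $T^{-\lambda}J$. For (b), let $U$ have columns $u_1,\dots,u_n$, with $u_1$ scaled by a constant so that $\det U=1$. Then $\|JU\|=\sigma_n\le\|J\|$. Dividing the $i$-th column of $JU$ by a power of $T$ of absolute value $\sigma_i$ gives a matrix of norm $1$ whose determinant has absolute value $1$. Such a matrix is an isometry, so $\Lambda=(JU)^{-1}$ has norm $\sigma_1^{-1}$.
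\end{proof}

\section{Counting with tangent lattices}\label{sec:counting}

In this section the positive integers $n,n',d,C$ are fixed and $m$ is a large integer. We say that $\Phi\in\Ki[X_1,\dots,X_n]^{n'}$ is \emph{admissible} if its entries have degree at most $d$ and coefficients of absolute value at most $q^{Cm}$. We write $J(x)$ for the Jacobian matrix of $\Phi$ at $x$, and set
$$\tau(x)=|\{y\in A^n:\|y\|\le q^{Cm},\ \|J(x)y\|\le1\}|.$$

\begin{thm}\label{thm:count}
Uniformly for admissible $\Phi$ and real $\sigma\ge0$, we have
$$|\{x\in A^n:\|x\|\le q^{Cm},\ \|\Phi(x)\|\le1,\ \tau(x)\le q^\sigma\}|\le q^{\sigma+o(m)}.$$
\end{thm}

This covers equations as well as inequalities, since a polynomial $v\in A$ vanishes if and only if $|Tv|\le1$.

\subsection{Reduction to large successive minima}
We deduce Theorem \ref{thm:count} from the following special case.

\begin{prop}\label{prop:rigid}
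Fix $\delta,\eta\in(0,1]$. Let $\Phi$ be admissible, and let $S\subseteq A^n$ be a set such that for every $x\in S$
\begin{enumerate}
\item[(i)] $\|x\|\le q^{Cm}$ and $\|\Phi(x)\|\le1$,
\item[(ii)] $\|J(x)y\|\ge q^{-Cm}\|y\|$ for all $y\in\Ki^n$,
\item[(iii)] $\|J(x)y\|\ge q^{\eta m}$ for all non-zero $y\in A^n$.
\end{enumerate}
Then $|S|<q^{\delta m}$, provided $m$ is large in terms of $q,n,n',d,C,\delta,\eta$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:count}, assuming Proposition \ref{prop:rigid}]
Let $S$ be the set in question. We may assume $\sigma\le n(Cm+1)$, as otherwise the bound is trivial. We append the entries $T^{-Cm}X_1,\dots,T^{-Cm}X_n$ to $\Phi$. This changes neither $S$ nor $\tau$, and now (ii) holds and $\tau(x)$ is the number of $y\in A^n$ with $\|J(x)y\|\le1$.

Fix $\eta\in(0,1]$ and put $\lambda=\lceil\eta m\rceil$. For $x\in S$, Lemma \ref{lem:reduced}(a) shows that the set
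$$\Omega_x=\{y\in A^n:\|J(x)y\|\le q^\lambda\}$$
has at most $q^{\sigma+n\lambda}$ elements. Let $\pi$ be an irreducible polynomial of degree $\lfloor\sigma\rfloor+n\lambda+2$, so that $|\pi|\ge2|\Omega_x|$. No non-zero $y\in\Omega_x$ is divisible by $\pi$, since otherwise $\Omega_x$ would contain $gy/\pi$ for every $g\in A$ with $|g|\le|\pi|$.

Choose $c\in A^n$ with $\|c\|<|\pi|$ uniformly at random. For each $x\in S$, with probability at least $1/2$ we have
\begin{equation}\label{eq:goodc}
c\cdot y\not\equiv0\pmod\pi\qquad\text{for all non-zero }y\in\Omega_x.
\end{equation}
Hence there exist $c$ and $b\in A$, with $|b|<|\pi|$, such that at least $|S|/(2|\pi|)$ elements $x\in S$ satisfy both \eqref{eq:goodc} and $c\cdot x\equiv b\pmod\pi$. For each of them write $c\cdot x-b=\pi x_0$, and note that $|x_0|\le q^{Cm}$.

We claim that the pairs $(x,x_0)$ satisfy (i)--(iii) for the map
$$(X,X_0)\mapsto\big(\Phi(X),\ T^{-Cm}X_0,\ T^\lambda(c\cdot X-\pi X_0-b)\big),$$
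which is admissible once $C$ is replaced by $nC+2n+3$. Conditions (i) and (ii) are clear. For (iii), let $(y,y_0)\in A^{n+1}$ be non-zero. If $c\cdot y\ne\pi y_0$ then the last entry of its image under the Jacobian has absolute value at least $q^\lambda$. Otherwise $y\ne0$ and $c\cdot y\equiv0\pmod\pi$, so $y\notin\Omega_x$ by \eqref{eq:goodc}. This proves the claim.

Proposition \ref{prop:rigid} with $\delta=\eta$ now gives
$$|S|\le2|\pi|q^{\eta m}\ll q^{\sigma+(n+1)\eta m}$$
for large $m$, and $\eta$ is arbitrary.
\end{proof}

The remainder of this section proves Proposition \ref{prop:rigid}.

\subsection{Coordinates for the derivatives}
Let $\Phi$ and $S$ be as in Proposition \ref{prop:rigid}, and put $C_1=(d+1)C+1$. Let $G_j$ be the vector of polynomials obtained by applying Lemma \ref{lem:chain} to the entries of $\Phi$.

\begin{lem}\label{lem:frames}
For each $x\in S$ there exist $U\in\mathrm{SL}_n(A)$ and an $n\times n'$ matrix $W$ over $A$, with $\|U\|,\|W\|\le q^{C_1m}$, such that the vectors $v_j=U^{-1}D_jx\in A^n$ satisfy
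$$\big\|v_j+T^{-C_1m}\,W\,G_j(x,Uv_1,\dots,Uv_{j-1})\big\|\le q^{-\eta m}\qquad\text{for all }j\ge1.$$
\end{lem}

\begin{proof}
Write $J=J(x)$, so that $\|J\|\le q^{dCm}$, and let $U$ and $\Lambda$ be given by Lemma \ref{lem:reduced}(b). By (ii) we have $\|U\|\le q^{Cm}\|JU\|\le q^{(d+1)Cm}$, and by (iii) we have $\|\Lambda\|\le q^{-\eta m}$.

Let $g_j=G_j(x,Uv_1,\dots,Uv_{j-1})$. By Lemma \ref{lem:chain} and (i),
$$\|JUv_j+g_j\|=\|D_j(\Phi(x))\|\le1.$$
Multiplying by $\Lambda$ gives $\|v_j+\Lambda g_j\|\le q^{-\eta m}$. Since $\|Uv_j\|=\|D_jx\|\le q^{Cm}$, we also see that $\|g_j\|\le q^{(d+1)Cm}$. Let $W$ be the polynomial part of $T^{C_1m}\Lambda$. Replacing $\Lambda$ by $T^{-C_1m}W$ changes $\Lambda g_j$ by a vector of norm at most $q^{-m}$, which completes the proof.
\end{proof}

We fix such a choice of $U$ and $W$ for each $x\in S$.

\subsection{Passing to a prime ideal}
Suppose that Proposition \ref{prop:rigid} is false. Then there is a sequence of counterexamples $(m_\nu,\Phi_\nu,S_\nu)$ with $m_\nu\to\infty$ and $|S_\nu|\ge q^{\delta m_\nu}$. Fix a non-principal ultrafilter $\cU$ on the set of indices $\nu$. Let $\bK\subseteq\bK_\infty$ be the ultrapowers of $K$ and $\Ki$, and let $\bS$ be the ultraproduct of the sets $S_\nu$. The operators $D_j$ act on $\bK_\infty$ termwise, and Lemma \ref{lem:chain} remains valid there.

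We introduce an $n$-vector $X$, an $n\times n$ matrix $U$ and an $n\times n'$ matrix $W$ of indeterminates. Their $n_0=n+n^2+nn'$ entries are the \emph{base variables}. For each $j\ge1$ we introduce a further $n$-vector $V_j$ of indeterminates, and we set
$$R=\bK[X,U,W,V_1,V_2,\dots].$$
Substituting $x,U,W,v_1,v_2,\dots$ from Lemma \ref{lem:frames} turns each element of $R$ into a function from $\bS$ to $\bK$. The vectors
$$Y_0=X,\qquad Y_j=UV_j\quad(j\ge1)$$
take the value $D_jx$ at $x\in\bS$.

If $\mathbf Z$ is the ultraproduct of subsets $Z_\nu\subseteq S_\nu$, we define
$$\size\mathbf Z=\lim_{\cU}\frac{\log_q|Z_\nu|}{m_\nu},$$
with $\log_q0=-\infty$. The size of a union of two such sets is the larger of their sizes. For finite $\cF\subset R$, the set $Z(\cF)$ of common zeros of $\cF$ in $\bS$ is of this form.

We call an ideal of $R$ \emph{thick} if $\size Z(\cF)\ge\delta$ for each of its finite subsets $\cF$. The zero ideal is thick, and so is the union of a chain of thick ideals. By Zorn's lemma we may fix an ideal $\fp$ which is maximal among thick ideals.

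\begin{lem}\label{lem:prime}
\begin{enumerate}
\item[(a)] An element $F\in R$ lies in $\fp$ if and only if it vanishes on $Z(\cF)$ for some finite $\cF\subset\fp$.
\item[(b)] If $F\notin\fp$ and $\cF\subset\fp$ is finite, then $\size\big(Z(\cF)\setminus Z(\{F\})\big)\ge\delta$.
\item[(c)] The ideal $\fp$ is prime.
\end{enumerate}
\end{lem}

\begin{proof}
If $F$ vanishes on some $Z(\cF)$ with $\cF\subset\fp$, then $\fp+(F)$ is thick, and so $F\in\fp$. This proves (a), the converse being trivial.

If $F\notin\fp$ then $\fp+(F)$ is not thick. Hence $\size Z(\cF\cup\{F\})<\delta$ for all sufficiently large finite $\cF\subset\fp$. Since $\size Z(\cF)\ge\delta$, this gives (b).

Clearly $1\notin\fp$. Suppose $F_1F_2\in\fp$ and $F_1,F_2\notin\fp$. For large finite $\cF\subset\fp$ containing $F_1F_2$, the set $Z(\cF)$ is the union of $Z(\cF\cup\{F_1\})$ and $Z(\cF\cup\{F_2\})$. Both have size less than $\delta$, which is a contradiction.
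\end{proof}

We let $L$ be the field of fractions of $R/\fp$, and use the same symbols for elements of $R$ and their images in $L$. As $\det U=1$ on $\bS$, in $L$ we have
\begin{equation}\label{eq:adj}
V_j=\operatorname{adj}(U)\,Y_j.
\end{equation}

\subsection{Transcendence degrees}
Let $r$ be a power of $p$, and define
$$E_r=\operatorname{trdeg}_{\bK}\bK(Y_0,\dots,Y_{r-1}),$$
the field being taken inside $L$. A vector $x\in A^n$ has $nr$ components of level $r$ in total, which we number by $c=1,\dots,nr$. By \eqref{eq:components} there are elements $z_{j,c}\in R$, for $j\ge0$, whose value at $x$ is the image under $D_{rj}$ of the $c$-th component. For each $j$, the $z_{j,c}$ span the same $\bK$-vector space as the entries of $Y_{rj},\dots,Y_{rj+r-1}$. We write $z_0=(z_{0,1},\dots,z_{0,nr})$, so that $E_r$ is the transcendence degree of $\bK(z_0)$.

\begin{lem}\label{lem:trdeg}
We have $\delta r/C\le E_r\le nr$.
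\end{lem}

\begin{proof}
The upper bound is clear. Choose a transcendence basis among the $z_{0,c}$. Each remaining $z_{0,c}$ satisfies a polynomial equation over this basis, which gives an element of $\fp$. Let $\cF$ be the set of these elements and let $F\notin\fp$ be the product of their leading coefficients.

A point of $Z(\cF)$ with $F\ne0$ is determined, up to boundedly many possibilities, by the $E_r$ components in the basis. Each component of an element of $S_\nu$ takes at most $q^{Cm_\nu/r+1}$ values. Hence $Z(\cF)\setminus Z(\{F\})$ has size at most $CE_r/r$, and Lemma \ref{lem:prime}(b) applies.
\end{proof}

It follows that
$$\theta=\inf_r\frac{E_r}{r}>0,$$
where $r$ runs over the powers of $p$.

Next we show that, for fixed $r$, all the $z_{j,c}$ can be expressed in terms of $z_0$ and of $E_r$ elements for each $j\ge1$.

\begin{lem}\label{lem:free}
Fix $r$ and write $E=E_r$. After renumbering the components, $z_{0,1},\dots,z_{0,E}$ is a transcendence basis of $\bK(z_0)$, and there exist a non-zero $\Delta\in\bK[z_0]\subseteq L$ and an integer $B$ with the following property.

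Call $z_{j,c}$ \emph{free} if $j\ge1$ and $c\le E$, and give it \emph{order} $j$. Say that an element of $L$ has \emph{type} $(a,j)$ if its product with $\Delta^a$ is a polynomial over $\bK$ in $z_0$ and the free elements, in which every monomial has degree at most $Ba$ in $z_0$ and total order at most $j$. Then $\Delta$ has degree at most $B$, and $z_{j,c}$ has type $(2j-1,j)$ for all $j\ge1$ and all $c$.
\end{lem}

\begin{proof}
We first check that $\bK(z_0)$ is separable over $\bK$. By Mac Lane's criterion, it suffices to show that if $F_1,\dots,F_h\in R$ are linearly independent modulo $\fp$, then so are their $p$-th powers. Suppose $\sum_ic_iF_i^p\in\fp$ with $c_i\in\bK$. Since $\F_q$ is perfect, $1,T,\dots,T^{p-1}$ is a basis of $\bK$ over $\bK^p$. Writing $c_i=\sum_{l<p}T^lc_{i,l}^p$, we find that
$$\sum_{l<p}T^l\Big(\sum_ic_{i,l}F_i\Big)^p$$
vanishes on some $Z(\cF)$ with $\cF\subset\fp$. The inner sums take values in $\bK$, so each of them vanishes on $Z(\cF)$. By Lemma \ref{lem:prime}(a) they lie in $\fp$, and hence every $c_{i,l}$ is zero.

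A separating transcendence basis can therefore be chosen among the generators $z_{0,c}$ (see \cite[Chapter VIII, \S4]{Lang}), and we number it $z_{0,1},\dots,z_{0,E}$. For $c>E$ there is then a polynomial $F_c$ over $\bK$ such that, in $L$,
$$F_c(z_{0,1},\dots,z_{0,E},z_{0,c})=0,\qquad\Delta_c\ne0,$$
where $\Delta_c$ is the derivative of $F_c$ with respect to its last variable at the same point. Put $\Delta=\prod_{c>E}\Delta_c$, and let $B$ be a positive integer which is at least $\deg\Delta+\max_c\deg F_c$. Types add under multiplication, and an element of type $(a,j)$ also has type $(a',j')$ for $a'\ge a$ and $j'\ge j$.

We now use induction on $j$. A free element $z_{j,c}$ has type $(0,j)$, so let $c>E$. We apply $D_{rj}$ to the identity $F_c=0$, which holds on some $Z(\cF)$ with $\cF\subset\fp$. By Lemmas \ref{lem:chain} and \ref{lem:prime}(a), in $L$ the element $\Delta_cz_{j,c}$ is a linear combination of terms $\mu_0\mu_1$. Here $\mu_0$ is a monomial in $z_0$ of degree at most $\deg F_c$, and $\mu_1$ is either a free element of order $j$ or a product $z_{i_1,c_1}\cdots z_{i_h,c_h}$ satisfying \eqref{eq:orders}. In the second case $\sum_l(2i_l-1)\le2j-2$. So in both cases $\mu_1$ has type $(2j-2,j)$. Since $\mu_0/\Delta_c$ has type $(1,0)$, the result follows.
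\end{proof}

\subsection{A determinant inequality}
Fix $\rho\in(0,1)$ and define
$$\gamma(u)=4u-2\min\{u,\rho\}.$$
Let $\ell$ be a power of $p$ with $\rho\ell\ge1$, and put
$$R_\ell=\bK[X,U,W,V_1,\dots,V_{\ell-1}],\qquad\fp_\ell=\fp\cap R_\ell.$$
We give each base variable the weight $\kappa=1/(d+2)$, and each entry of $V_j$ the weight
$$\omega_j=\ell\gamma(j/\ell)-1=4j-2\min\{j,\rho\ell\}-1.$$
Since $\gamma$ is convex and $\gamma(0)=0$, the sequence $\omega_j+1$ is superadditive. Also $\omega_1=1$ and $\omega_{j+1}\ge\omega_j+2$. Considering the cases $h=0$, $h=1$ and $h\ge2$ separately, we see that \eqref{eq:orders} implies
\begin{equation}\label{eq:super}
\omega_{i_1}+\dots+\omega_{i_h}\le\omega_j-1.
\end{equation}

For a monomial $\mu\in R_\ell$ we write $\wt\mu$ for its weight, $\deg_0\mu$ for its degree in the base variables, and $\deg_1\mu$ for its degree in the remaining variables. We let $\ord\mu$ be its weight when the base variables are given weight $0$ and the entries of $V_j$ are given weight $j$. Finally, $\cN$ is the set of standard monomials of $\fp_\ell$ with respect to $\wt$, and $\cN(H)$ is the subset on which $\wt\mu\le H$.

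\begin{lem}\label{lem:det}
For every $H\ge0$,
$$\eta\sum_{\mu\in\cN(H)}\deg_1\mu\le C_1\sum_{\mu\in\cN(H)}\deg_0\mu.$$
\end{lem}

\begin{proof}
Let $\cF$ be a finite set of generators of $\fp_\ell$. By Lemma \ref{lem:prime}(a), an element of $R_\ell$ vanishes on $Z(\cF)$ if and only if it lies in $\fp_\ell$. So the elements $\mu_1<\dots<\mu_h$ of $\cN(H)$ are linearly independent as functions on $Z(\cF)$, and there are points $x_1,\dots,x_h\in Z(\cF)$ with
$$\det\big(\mu_i(x_l)\big)_{i,l}\ne0.$$

Consider the vectors of polynomials over $\bK_\infty$ given by
$$\widetilde V_j=V_j+T^{-C_1m}\,W\,G_j(X,UV_1,\dots,UV_{j-1}),$$
where the coefficients are obtained from the sequence of counterexamples. Each monomial in $\widetilde V_j-V_j$ has degree at most $d+1$ in the base variables, and its other variables have indices satisfying \eqref{eq:orders}. By \eqref{eq:super}, its weight is at most $(d+1)\kappa+\omega_j-1<\omega_j$.

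Let $\widetilde\mu_i$ be the result of replacing every $V_j$ by $\widetilde V_j$ in $\mu_i$. Then $\widetilde\mu_i-\mu_i$ is a combination of monomials of weight less than $\wt\mu_i$. By Lemma \ref{lem:standard}, it agrees on $Z(\cF)$ with a $\bK_\infty$-linear combination of $\mu_1,\dots,\mu_{i-1}$. Hence
$$\det\big(\widetilde\mu_i(x_l)\big)_{i,l}=\det\big(\mu_i(x_l)\big)_{i,l}\ne0.$$
The same relation therefore holds for some index $\nu$, with points of $S_\nu$ and $m=m_\nu$. For this index, the second determinant is a non-zero element of $A$, so its absolute value is at least $1$. By Lemma \ref{lem:frames}, the first determinant has absolute value at most
$$\prod_{i=1}^hq^{(C_1\deg_0\mu_i-\eta\deg_1\mu_i)m}.$$
Comparing these bounds gives the result.
\end{proof}

\subsection{Counting standard monomials}
We will compare the two sums
$$\Sigma=\sum_{\mu\in\cN}\exp\Big(-\frac{\wt\mu}{\ell}\Big),\qquad
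\Sigma'=\sum_{\mu\in\cN}\exp\Big(-\frac{\kappa\deg_0\mu+4\ord\mu}{\ell}\Big).$$
Lemma \ref{lem:det} implies that they are fairly close.

\begin{lem}\label{lem:close}
With $C_2=3C_1n_0/(\kappa\eta)$, we have $\log\Sigma-\log\Sigma'\le C_2\rho\ell$.
\end{lem}

\begin{proof}
Let $\mathbb E$ denote the expectation over $\cN$ when $\mu$ has probability $\exp(-\wt\mu/\ell)/\Sigma$. Multiplying the inequality of Lemma \ref{lem:det} by $\exp(-H/\ell)$ and integrating over $H\ge0$ gives
$$\eta\,\mathbb E[\deg_1\mu]\le C_1\mathbb E[\deg_0\mu].$$
The set $\cN$ is closed under taking divisors. So if we condition on all the other exponents, the exponent of a given base variable has a geometric distribution with ratio $\exp(-\kappa/\ell)$, possibly truncated from above. Its mean is at most $\ell/\kappa$. Thus
$$\mathbb E[\deg_1\mu]\le\frac{C_1n_0\ell}{\kappa\eta}.$$
Since $4j-\omega_j\le3\rho\ell$ for all $j$, Jensen's inequality gives
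$$\Sigma'/\Sigma\ge\mathbb E[\exp(-3\rho\deg_1\mu)]\ge\exp\big(-3\rho\,\mathbb E[\deg_1\mu]\big),$$
and the result follows.
\end{proof}

We now estimate each sum separately. Let
$$\varphi(u)=-\log(1-\exp(-u)),\qquad u>0.$$
This function is positive, decreasing and convex. It is integrable near $0$, where it tends to infinity.

\begin{lem}\label{lem:sums}
Fix $\xi>0$, and fix a power $r$ of $p$ such that $E=E_r$ satisfies $E/r\le\theta+\xi$. As $\ell\to\infty$ through the powers of $p$, we have
\begin{align}
\log\Sigma'&\le\frac{E\ell}r\int_0^1\varphi(4u)\,du+o(\ell),\label{eq:upper}\\
\log\Sigma&\ge\frac{E\ell}r\int_0^1\varphi(\gamma(u))\,du-\ell\int_0^\xi\varphi(2u/n)\,du-o(\ell).\label{eq:lower}
\end{align}
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{lem:free}, and assume $\ell>r$.

\textit{The upper bound.} Let $\mu\in R_\ell$ be a monomial with $\deg_0\mu=H_0$ and $\ord\mu=H_1$. We use \eqref{eq:adj}, and then write each entry of $Y_i$ as a linear combination of the $z_{\lfloor i/r\rfloor,c}$. Since $\deg_1\mu\le H_1$, Lemma \ref{lem:free} shows that in $L$ the element $\Delta^{2H_1}\mu$ is a linear combination of products of the following two factors:
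\begin{itemize}
\item a monomial in the base variables and $z_0$, of degree at most $H_0+(n+2B)H_1$;
\item a monomial in the free elements $z_{j,c}$ with $j<\ell/r$, of total order at most $H_1/r$.
\end{itemize}
For any $\beta>0$, the number of possibilities for the second factor is at most $\exp(\beta H_1/\ell)\,\Pi(\beta)$, where
$$\Pi(\beta)=\prod_{j=1}^{\ell/r-1}\big(1-\exp(-\beta rj/\ell)\big)^{-E}.$$
The standard monomials are linearly independent in $L$, and $\Delta\ne0$. So the number of $\mu\in\cN$ with $\deg_0\mu=H_0$ and $\ord\mu=H_1$ is at most
$$\big(1+H_0+(n+2B)H_1\big)^{n_0+nr}\exp(\beta H_1/\ell)\,\Pi(\beta).$$
Taking $\beta=4-1/\ell$ and summing over $H_0$ and $H_1$, we obtain $\Sigma'\le\ell^{O(1)}\Pi(\beta)$, where the implied constant does not depend on $\ell$. As $\varphi$ is decreasing,
$$\log\Pi(\beta)=E\sum_{j=1}^{\ell/r-1}\varphi(\beta rj/\ell)\le\frac{E\ell}r\int_0^1\varphi(\beta u)\,du,$$
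and \eqref{eq:upper} follows.

\textit{The lower bound.} By Lemma \ref{lem:free}, the field $\bK(Y_0,\dots,Y_{\ell-1})$ is algebraic over the subfield generated by the $z_{j,c}$ with $0\le j<\ell/r$ and $c\le E$. We choose a transcendence basis among these $E\ell/r\le(\theta+\xi)\ell$ elements. It has $E_\ell\ge\theta\ell$ members, so it omits at most $\xi\ell$ of them. Let $\mathcal B$ be the set of pairs $(j,c)$ with $j\ge1$ that occur in the basis.

For $(j,c)\in\mathcal B$, the polynomial $z_{j,c}$ lies in $R_\ell$ and each of its monomials has weight at most
$$\kappa+\omega_{rj+r-1}\le\ell\gamma\big(r(j+1)/\ell\big).$$
Assign this last quantity to $z_{j,c}$ as its weight. The monomials in the $z_{j,c}$ with $(j,c)\in\mathcal B$ are linearly independent modulo $\fp$. By Lemma \ref{lem:standard}, at most $|\cN(H)|$ of them have weight at most $H$. Multiplying by $\exp(-H/\ell)/\ell$ and integrating over $H\ge0$, we find that
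$$\log\Sigma\ge\sum_{(j,c)\in\mathcal B}\varphi\big(\gamma(r(j+1)/\ell)\big).$$
The same sum, taken over all pairs with $1\le j<\ell/r$ and $c\le E$, equals
$$\frac{E\ell}r\int_0^1\varphi(\gamma(u))\,du+o(\ell).$$
Since $\gamma(u)\ge2u$ and $E\le nr$, its $i$-th largest term is at most $\varphi(2i/(n\ell))$. So the terms missing from $\mathcal B$, of which there are at most $\xi\ell$, contribute at most $\ell\int_0^\xi\varphi(2u/n)\,du$. This proves \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
We have $\gamma(u)\le4u$ for all $u$, and $\gamma(u)=4u-2\rho$ for $u\ge\rho$. By the convexity of $\varphi$,
\begin{align*}
\int_0^1\big(\varphi(\gamma(u))-\varphi(4u)\big)\,du&\ge-2\rho\int_\rho^1\varphi'(4u)\,du\\
&=\frac\rho2\big(\varphi(4\rho)-\varphi(4)\big).
\end{align*}
We combine Lemmas \ref{lem:close} and \ref{lem:sums}, divide by $\ell$ and let $\ell\to\infty$. Since $E/r\ge\theta$, this gives
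$$\frac{\theta\rho}2\big(\varphi(4\rho)-\varphi(4)\big)\le C_2\rho+\int_0^\xi\varphi(2u/n)\,du.$$
The parameter $r$ no longer appears, so we may let $\xi\to0$ and conclude that
$$\theta\big(\varphi(4\rho)-\varphi(4)\big)\le2C_2.$$
Here $\theta>0$ and $C_2$ do not depend on $\rho$. Letting $\rho\to0$ gives a contradiction. This completes the proof of Proposition \ref{prop:rigid}, and hence of Theorem \ref{thm:count}.\qed

\section{Fractions with power denominators}\label{sec:fractions}

\subsection{A spacing estimate}
The next lemma is used for both Theorem \ref{thm:K} and Theorem \ref{thm:sieve}. Its tangent computation takes a logarithmic derivative, as in \cite{Saw}. Tangent spaces are applied to the spacing of such fractions in \cite{BBCL}, where the points are then counted by B\'ezout's theorem.

\begin{lem}\label{lem:fractions}
Fix positive integers $j_1,\dots,j_l$, none divisible by $p$. Let $\alpha\in\Ki$ and let $d_1,\dots,d_l$ be integers in $[0,m]$. Consider the tuples $(b,g_1,\dots,g_l)\in A^{l+1}$ in which the $g_i$ are monic, pairwise coprime and coprime to $b$, with $\deg g_i=d_i$. The number of these for which
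$$\Bigg|\alpha-\frac b{g_1^{j_1}\cdots g_l^{j_l}}\Bigg|\le q^{-(j_1+1)d_1-\dots-(j_l+1)d_l}$$
is at most $q^{o(m)}$, uniformly in $\alpha$ and $d_1,\dots,d_l$.
\end{lem}

\begin{proof}
Write $g=g_1^{j_1}\cdots g_l^{j_l}$ and $D=d_1+\dots+d_l$. Shifting $b$ by a multiple of $g$, we may assume $\alpha\in\T$, and then $|b|\le|g|$. Put $g_i=T^{d_i}+h_i$. We apply Theorem \ref{thm:count} to the points $(b,h_1,\dots,h_l)$ and the map $\Phi$ with entries
$$T^{1-d_1}h_1,\ \dots,\ T^{1-d_l}h_l,\qquad T^D\Big(\alpha\prod_i(T^{d_i}+h_i)^{j_i}-b\Big).$$
This is admissible for a constant $C$ depending only on the $j_i$, and our points satisfy $\|\Phi\|\le1$. It suffices to show that $\tau\le q$ at each of them.

Let $(y_0,y_1,\dots,y_l)$ be a vector counted by $\tau$. Then $|y_i|<|g_i|$ for $i\ge1$, and
$$|\alpha g\psi-y_0|\le q^{-D},\qquad\text{where}\quad\psi=\sum_{i=1}^l\frac{j_iy_i}{g_i}.$$
As $|\psi|<1$ and $|\alpha g-b|\le q^{-D}$, we deduce that $|b\psi-y_0|\le q^{-D}$. Thus $(b\psi-y_0)g_1\cdots g_l$ is a polynomial of absolute value at most $1$, that is, an element of $\F_q$.

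This element depends $\F_q$-linearly on $(y_0,\dots,y_l)$. If it is zero, then reducing modulo $g_i$ and using the coprimality conditions and $p\nmid j_i$ shows that $g_i\mid y_i$. Hence $y_i=0$ for all $i\ge1$, and then $y_0=0$. So the linear map is injective and $\tau\le q$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}
The function $S(\alpha)=\sum_{u\in\cI_N}c_ue(\alpha u)$ is constant on each of the $q^N$ cosets of $\{|\alpha|<q^{-N}\}$ in $\T$. By orthogonality, the sum of $|S|^2$ over these cosets is $q^N\sum_u|c_u|^2$.

Let $0\le D\le Q$. Each coset can be covered by $\max\{1,q^{(k+1)D-N}\}$ closed balls of radius $q^{-(k+1)D}$. By Lemma \ref{lem:fractions} with $l=1$ and $j_1=k$, each ball contains at most $q^{o(Q)}$ of the fractions $a/g^k$ with $\deg g=D$. Summing over $D$, each coset contains at most $q^{o(Q)}(1+q^{(k+1)Q-N})$ of our fractions, and the result follows.\qed

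\section{Sums of powers}\label{sec:powers}

Throughout this section we assume $p>k$.

\subsection{Proof of Theorem \ref{thm:K}}
Let $\cS_m$ be the set of non-zero squarefree elements of $\cI_m$, and define
$$M(\alpha)=|\{x\in\cS_m:|\{\alpha x^{k-1}\}|<q^{-m}\}|.$$
This counts the squarefree points of the singular locus studied in \cite{Saw}. We first bound its $k$-th moment.

\begin{lem}\label{lem:moment}
We have
$$\int_\T M(\alpha)^k\,d\alpha\le q^{o(m)}.$$
\end{lem}

\begin{proof}
Suppose $x$ is counted by $M(\alpha)$, and let $a$ be the polynomial part of $\alpha x^{k-1}$. Write $a/x^{k-1}=b/g$ in lowest terms, with $g$ monic. Since $x$ is squarefree, there is a unique factorisation
$$x=cg_0g_1\cdots g_{k-1},\qquad g=g_1g_2^2\cdots g_{k-1}^{k-1},$$
with $c\in\F_q^*$ and the $g_j$ monic and pairwise coprime. Put $d_j=\deg g_j$ and $D=d_0+\dots+d_{k-1}<m$. Then
\begin{equation}\label{eq:approx}
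|\alpha-b/g|<q^{-m-(k-1)D}.
\end{equation}

For $\mathbf d=(d_0,\dots,d_{k-1})$ with sum $D<m$, let $N_{\mathbf d}(\alpha)$ count the tuples $(b,g_1,\dots,g_{k-1})$ which satisfy \eqref{eq:approx}, where the $g_j$ are monic of degree $d_j$, pairwise coprime and coprime to $b$. Allowing for the choice of $c$ and $g_0$, we have
\begin{equation}\label{eq:types}
M(\alpha)\le\sum_{\mathbf d}q^{d_0+1}N_{\mathbf d}(\alpha),
\end{equation}
and this sum has at most $m^k$ terms.

Note that
\begin{equation}\label{eq:degrees}
\sum_{j=1}^{k-1}(j+1)d_j\le k(D-d_0)\le m+(k-1)D-kd_0.
\end{equation}
None of the exponents $1,\dots,k-1$ is divisible by $p$, so Lemma \ref{lem:fractions} gives $N_{\mathbf d}(\alpha)\le q^{o(m)}$ for all $\alpha$. Next, if $\alpha\in\T$ then \eqref{eq:approx} forces $|b|<|g|$. This leaves at most $q^{\sum_{j\ge1}(j+1)d_j}$ tuples, each of which is counted on a set of measure $q^{-m-(k-1)D}$. By \eqref{eq:degrees},
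$$\int_\T N_{\mathbf d}(\alpha)\,d\alpha\le q^{-kd_0}.$$
Combining the two estimates for $N_{\mathbf d}$, we obtain
$$\int_\T\big(q^{d_0+1}N_{\mathbf d}(\alpha)\big)^k\,d\alpha\le q^{o(m)}.$$
The result follows from \eqref{eq:types} and H\"older's inequality.
\end{proof}

We can now prove the theorem for squarefree variables. Let
$$f_m^*(\alpha)=\sum_{x\in\cS_m}e(\alpha x^k).$$

\begin{lem}\label{lem:squarefree}
We have
$$\int_\T|f_m^*(\alpha)|^{2k}\,d\alpha\le q^{km+o(m)}.$$
\end{lem}

\begin{proof}
For $x\in\cS_m^k$, define
$$\tau(x)=|\{y\in\cI_m^k:x_1^{k-1}y_1+\dots+x_k^{k-1}y_k=0\}|.$$
This equals $q^\sigma$ for some integer $\sigma\in[0,km]$. For $N\in\cI_{km}$, let $r_\sigma(N)$ count the $x\in\cS_m^k$ with $x_1^k+\dots+x_k^k=N$ and $\tau(x)=q^\sigma$. Since $p\nmid k$, the function $\tau$ is the one attached in Section \ref{sec:counting} to the map
$$\Phi(X)=\big(T^{1-m}X_1,\ \dots,\ T^{1-m}X_k,\ T(X_1^k+\dots+X_k^k-N)\big),$$
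which is admissible with $C=k$. Theorem \ref{thm:count} thus gives
$$r_\sigma(N)\le q^{\sigma+o(m)},$$
uniformly in $N$ and $\sigma$. By orthogonality and the Cauchy--Schwarz inequality,
\begin{align*}
\int_\T|f_m^*(\alpha)|^{2k}\,d\alpha&=\sum_N\Big(\sum_\sigma r_\sigma(N)\Big)^2\\
&\le q^{o(m)}\sum_N\sum_\sigma q^\sigma r_\sigma(N)=q^{o(m)}\sum_{x\in\cS_m^k}\tau(x).
\end{align*}
Using orthogonality once more, together with \eqref{eq:linear},
$$\sum_{x\in\cS_m^k}\tau(x)=\int_\T\Big(\sum_{x\in\cS_m}\sum_{y\in\cI_m}e(\alpha x^{k-1}y)\Big)^kd\alpha=q^{km}\int_\T M(\alpha)^k\,d\alpha.$$
The result now follows from Lemma \ref{lem:moment}.
\end{proof}

It remains to remove the squarefree condition. Every non-zero $x\in\cI_m$ is uniquely of the form $uw^2$ with $w$ monic and $u\in\cS_{m-2\deg w}$. Hence
$$f_m(\alpha)=1+\sum_{\substack{w\text{ monic}\\2\deg w<m}}f^*_{m-2\deg w}(\alpha w^{2k}).$$
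By orthogonality, replacing $\alpha$ by $\alpha w^{2k}$ does not change the $2k$-th moment of any summand. So for every $\varepsilon>0$, Minkowski's inequality and Lemma \ref{lem:squarefree} give
$$\Big(\int_\T|f_m(\alpha)|^{2k}\,d\alpha\Big)^{1/(2k)}\ll1+\sum_{0\le i<m/2}q^i\,q^{(m-2i)(1/2+\varepsilon)}\ll q^{(1/2+\varepsilon)m}.$$
This completes the proof of Theorem \ref{thm:K}.\qed

\subsection{Proof of Theorem \ref{thm:waring}}
With $m=h+1$ we have
$$R_{s,k}(N)=\int_\T f_m(\alpha)^se(-N\alpha)\,d\alpha.$$
Lemma \ref{lem:major} evaluates the contribution of $\mathfrak M_m$. On the complement we apply Lemma \ref{lem:weyl} to $s-2k\ge1$ of the factors and Theorem \ref{thm:K} to the others. This gives
\begin{align*}
\int_{\T\setminus\mathfrak M_m}|f_m(\alpha)|^s\,d\alpha&\le q^{(s-2k)(1-2^{1-k})m+km+o(m)}\\
&\le q^{(s-k-2^{1-k})m+o(m)},
\end{align*}
which is absorbed by the error term after decreasing $\delta$ if necessary.\qed

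\appendix
\section{Notation guide for Section \ref{sec:counting}}\label{app}

\begin{center}
\begin{tabular}{p{2.8cm}p{8.8cm}}
\hline
$\Phi$, $J(x)$ & an admissible map and its Jacobian matrix\\
$\tau(x)$ & the number of short tangent vectors at $x$\\
$D_j$ & the $j$-th Hasse derivative with respect to $T$\\
$\bK$, $\bS$ & the ultrapower of $K$ and the ultraproduct of the sets of solutions\\
$X,U,W$ & the base variables: a solution, a reduced basis of its tangent lattice, and an approximate left inverse\\
$Y_j$, $V_j$ & the $j$-th derivative, in the standard basis and in the reduced basis\\
$\fp$, $L$ & a maximal thick ideal of $R$ and the field of fractions of $R/\fp$\\
$z_{j,c}$ & the derivatives of the components of level $r$\\
$E_r$, $\theta$ & the transcendence degree of $\bK(Y_0,\dots,Y_{r-1})$ and the infimum of $E_r/r$\\
$\kappa$, $\omega_j$ & the weights of the base variables and of $V_j$\\
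$\cN$ & the standard monomials of $\fp\cap R_\ell$\\
\hline
\end{tabular}
\end{center}

\end{document}
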